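\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\tf}{\tilde f}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\smallskip\noindent{\it Step #1.}}

\begin{document}

\title[Unconditional uniqueness for the Landau equation]
{Unconditional uniqueness for the spatially homogeneous Landau equation
with soft and Coulomb potentials}
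\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove uniqueness theorems for the spatially homogeneous Landau equation
with $\ga\in[-3,0)$ that hold among all weak solutions. For $\ga\in(-2,0)$,
every probability measure with finite energy generates exactly one solution,
and away from Dirac masses the flow is locally Lipschitz for the quadratic
Wasserstein distance. For $\ga=-2$, finite mass, energy and entropy suffice.
For $\ga\in[-3,-2)$, we treat data in a critical weighted Lebesgue space, plus
finitely many scale-invariant singularities of arbitrary size, such as
$K|v|^{-2}$ in the Coulomb case. It follows that every H-solution with nine
moments is smooth at positive times. Uniqueness for general data with finite
entropy remains open when $\ga<-2$.
\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{The Landau equation}

Let $\ga\in[-3,0)$. For $z\in\R^3\setminus\{0\}$, put
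$$a(z)=|z|^\ga(|z|^2I-z\otimes z),\qquad b(z)=\dv a(z)=-2|z|^\ga z,$$
and set $a(0)=0$, $b(0)=0$. With $A_f=a*f$ and $B_f=b*f$, the homogeneous
Landau equation for a velocity distribution $f_t$ reads
\begin{equation}\label{landau}
\partial_tf=\tfrac12\dv(A_f\nabla f-B_ff)=\tfrac12A_f:D^2f+\Gamma[f]f .
\end{equation}
Here $\Gamma[f]=-\frac12\dv B_f$ equals $(3+\ga)|\cdot|^\ga*f$ if $\ga>-3$, and
$4\pi f$ in the Coulomb case $\ga=-3$. The potential is called moderately soft
if $\ga\in[-2,0)$ and very soft if $\ga\in[-3,-2)$.

\subsection{Existing results and goals}

Villani \cite{V98} constructed global solutions, called H-solutions, for all
data with finite mass, energy and entropy. Fournier and Gu\'erin \cite{FG}
proved, for $\ga>-3$, a Wasserstein stability inequality for solutions such
that $\||\cdot|^\ga*f_t\|_\infty$ is integrable in time. For $\ga\in(-2,0)$,
they obtained such solutions when $f_0$ has finite entropy and a moment of
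order larger than $\ga^2/(2+\ga)$, an order which tends to infinity as
$\ga\to-2$. Fournier and Hauray \cite{FH} extended uniqueness, for such data,
to all measure solutions when $\ga\in(-1,0)$. Wu \cite{Wu} treated $\ga=-2$
with $L^p$ data.

For $\ga=-3$, uniqueness holds in $L^1([0,T],L^\infty)$ by Fournier \cite{F10},
and in Prodi--Serrin classes by \cite{CG,ABDL}. Guillen and Silvestre \cite{GS}
showed that smooth solutions do not blow up. Solutions that are smooth for
$t>0$ were then built from rough data, see \cite{GGL,Ji} and the estimate of
\cite{Xu}. The roughest data for which we know of a uniqueness theorem are
those of Gualdani and Sun \cite{GSun} (weighted $L^{3/2}$) and of He, Ji and
Luo \cite{HJL} (a weighted space logarithmically smaller than $H^{-1/2}$); see
\cite{GGN} for a recent account. All these theorems compare solutions that are
assumed to have some extra regularity. Tabary \cite{Ta} proved uniqueness among
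all H-solutions, for data of class $C^{2+\delta}$ lying between two multiples
of a Maxwellian.

Our goal is to remove the extra regularity assumed on the solutions, and to
enlarge the class of data. We obtain uniqueness among all weak solutions in the
following cases.

\smallskip

(a) $\ga\in(-2,0)$, and $f_0$ is any probability measure with finite energy.

(b) $\ga=-2$, and $f_0$ has finite mass, energy and entropy.

(c) $\ga\in[-3,-2)$, and $f_0$ lies in a critical weighted Lebesgue space, up
to finitely many singularities $K|v-x_i|^{-(5+\ga)}$ with $K$ arbitrary.

\smallskip

Points (a) and (b) settle the uniqueness of H-solutions for moderately soft
potentials. When $\ga=-3$, the data in (c) need not belong to $L^{3/2}$ or to
$H^{-1/2}$, but they do not include all those of \cite{HJL}. One would like (b)
to hold for every $\ga\in[-3,-2)$. We neither prove nor disprove this. We show
that, given nine moments, H-solutions can branch only at time $0$.

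\subsection{Some notation}

We write $\jp v=(1+|v|^2)^{1/2}$, $\BB(x,r)$ for closed balls, and $z=v-v_*$
inside integrals. The set $\cP_2$ of probability measures with finite second
moment carries the quadratic Wasserstein distance $\cW_2$. We put
$m_k(f)=\int|v|^kf(dv)$, $H(f)=\int f\log f$, and
$$J_\alpha(f,v)=\int|z|^\alpha f(dv_*),\qquad
J_\alpha(f)=\sup_vJ_\alpha(f,v),\qquad
U_f=\tfrac12\operatorname{tr}A_f .$$
Thus $U_f(v)=\int_{z\ne0}|z|^{\ga+2}f(dv_*)$ and $0\le A_f\le U_fI$.

\subsection{Weak solutions}

For $\varphi\in C^2(\R^3)$, let
$$\cL\varphi(v,v_*)=\tfrac14a(z):\big(D^2\varphi(v)+D^2\varphi(v_*)\big)
+\tfrac12b(z)\cdot\big(\nabla\varphi(v)-\nabla\varphi(v_*)\big),$$
so that $|\cL\varphi|\le C\|D^2\varphi\|_\infty|z|^{\ga+2}$.

\begin{defi}\label{def}
A weak solution on $[0,T]$ is a narrowly continuous family $(f_t)$ in $\cP_2$,
with $\sup_tm_2(f_t)<\infty$, such that for all $\varphi\in C^2_c(\R^3)$ and
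$t\le T$,
\begin{equation}\label{weak}
\int\varphi\,df_t=\int\varphi\,df_0
+\int_0^t\iint\cL\varphi(v,v_*)f_s(dv)f_s(dv_*)\,ds .
\end{equation}
If $\ga<-2$, we also require that
$j(t):=1+\sup_v\jp v^{-3}J_{\ga+1}(f_t,v)$ belong to $L^1(0,T)$.
\end{defi}

If $\ga<-2$, then $|z|^{\ga+2}\le1+|z|^{(\ga+1)/2}$, whence
\begin{equation}\label{Uj}
U_{f_t}(v)\le 2j(t)\jp v^2 .
\end{equation}
So \eqref{weak} always makes sense. By truncation it extends to every $\varphi$
with bounded Hessian. Momentum and energy are therefore conserved, and
$t\mapsto f_t$ is continuous for $\cW_2$.

No entropy condition is imposed. The definition contains that of \cite{FG},
which asks for $J_{\ga+1}(f_t)\in L^1(0,T)$ when $\ga<-1$. It also contains all
H-solutions. For $\ga\ge-2$ this is in \cite{V98}. For $\ga<-2$, Desvillettes
\cite{D} showed that H-solutions satisfy \eqref{weak} and
\begin{equation}\label{desv}
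\int_0^T\!\!\int\jp v^\ga|\nabla\sqrt{f_t}|^2\,dv\,dt<\infty .
\end{equation}
Hardy's inequality gives
$J_{\ga+1}(f_t,v)\le C+C\int_{\BB(v,2)}|\nabla\sqrt{f_t}|^2$, so that
$j\in L^1(0,T)$.

\subsection{Main results}

For $\ga>-2$, the inequality of \cite{FG} holds with no assumption on the
solutions.

\begin{thm}\label{thmA}
(i) Let $\ga\in(-2,0)$. Every $f_0\in\cP_2$ is the initial value of exactly one
weak solution on $[0,\infty)$. Let $T>0$, and let $\mathcal K$ be a compact
subset of $\cP_2$ containing no Dirac mass. There is a constant $C$ such that,
for $f_0,\tf_0\in\mathcal K$ and $t\in(0,T]$,
$$J_\ga(f_t)\le Ct^{\ga/2},\qquad
\cW_2(f_t,\tf_t)\le\cW_2(f_0,\tf_0)\exp\big(Ct^{1+\ga/2}\big).$$

(ii) Let $\ga=-2$. If $f_0\in\cP_2$ has no atom and is not carried by a plane,
any two weak solutions starting from $f_0$ coincide near $t=0$. If
$f_0\in\cP_2$ has finite entropy, there is exactly one weak solution on
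$[0,\infty)$.
\end{thm}

For very soft potentials, the critical exponent is $p_c=3/(5+\ga)\in(1,3/2]$.

\begin{thm}\label{thmB}
Let $\ga\in[-3,-2)$, and let $f_0\in\cP_2$ have a density satisfying one of the
following conditions.

\smallskip
\noindent{\rm(H1)} There are $K\ge0$, $x_1,\dots,x_n\in\R^3$ and $g\ge0$ with
$\jp v^{|\ga|}g\in L^{p_c}$ such that
$$f_0(v)\le g(v)+K\sum_{i=1}^n|v-x_i|^{-(5+\ga)}\ind_{\{|v-x_i|\le1\}} .$$

\noindent{\rm(H2)} $f_0\in L^p$ for some $p>3/(3+\ga)$, with $p=\infty$ if
$\ga=-3$.

\smallskip
\noindent Then any two weak solutions on $[0,T]$ starting from $f_0$ coincide
near $t=0$. If one of them lies in $L^\infty_{loc}((0,T],L^\infty)$, they
coincide on $[0,T]$.
\end{thm}

No smallness is needed on $K$, for the following reason. Either the singularity
at $x_i$ makes $A_{f_0}(x_i)$ infinite in every direction, or it is weaker than
the bound in (H1) suggests.

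\subsection{Applications}

Combining Theorem \ref{thmB} with the estimates of \cite{GS,Ji,Xu} gives global
statements.

\begin{cor}\label{cor}
Let $\ga\in[-3,-2)$ and $f_0\in\cP_2$.

(i) Assume {\rm(H1)} or {\rm(H2)}. If $\ga>-3$, assume also
$m_{2-\ga}(f_0)<\infty$. Then there is exactly one weak solution on
$[0,\infty)$.

(ii) Assume only $H(f_0)<\infty$ and $m_9(f_0)<\infty$. Then every H-solution
is smooth for $t>0$ and lies in $L^\infty_{loc}((0,\infty),L^\infty)$. Two
H-solutions that agree at some time $s>0$ agree at all later times.
\end{cor}

Point (ii) concerns all H-solutions, not only limits of smooth ones. For
suitable solutions, the set of singular times was shown in \cite{GGIV} to have
Hausdorff dimension at most $1/2$ when $\ga=-3$.

\subsection{Plan of the paper}

Section \ref{s2} turns the inequality of \cite{FG} into a uniqueness criterion
of Nagumo type \cite{Nag}. Section \ref{s3} proves Theorem \ref{thmA} with
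Gaussian test functions. Section \ref{s4} contains a comparison principle for
arbitrary weak solutions, based on a commutator estimate in the spirit of
DiPerna and Lions \cite{DL}. Section \ref{s5} proves Theorem \ref{thmB}. There
we use Nash's argument \cite{Nash} and the iteration of Weissler \cite{We}. For
$\ga=-3$ we also use a negative Sobolev norm, as \cite{HJL,GSun} do. Section
\ref{s6} proves Corollary \ref{cor}.

\section{A uniqueness criterion}\label{s2}

We recall two known results.

\begin{prop}\label{known}
Let $f,\tf$ be weak solutions on $[s,t]$.

(i) \cite{FG} Let $\ga\in(-3,0)$, and assume that $J_\ga(f_r)+J_\ga(\tf_r)$ is
integrable on $[s,t]$. Then, for a constant $C_\ga$ depending only on $\ga$,
\begin{gather}
\cW_2^2(f_t,\tf_t)\le\cW_2^2(f_s,\tf_s)
\exp\Big(C_\ga\int_s^t\big(J_\ga(f_r)+J_\ga(\tf_r)\big)dr\Big),\label{fg}\\
\cW_2(f_s,f_t)\le\Big(2\int_s^t\|U_{f_r}\|_\infty dr\Big)^{1/2}
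+\int_s^t\|B_{f_r}\|_\infty dr .\label{fg2}
\end{gather}

(ii) \cite{F10} Let $\ga=-3$. If $f,\tf\in L^1([s,t],L^\infty)$ and
$f_s=\tf_s$, then $f=\tf$.
\end{prop}

Inequality \eqref{fg} is the main theorem of \cite{FG}. Inequality \eqref{fg2}
follows from \cite[Proposition 2.1]{FG}, which gives a diffusion process with
marginals $f_r$, drift $B_{f_r}$ and covariance $A_{f_r}$. In \cite{FG}, one
solution is assumed to have a density. This serves only to select the optimal
transport plans measurably in time, which is always possible by
\cite[Corollary 5.22]{V09}.

\begin{lem}\label{nagumo}
Let $\ga\in(-3,-2]$, and let $f,\tf$ be weak solutions with $f_0=\tf_0$. If
$t\,(J_\ga(f_t)+J_\ga(\tf_t))\le1/(|\ga|C_\ga)$ on $(0,t_1]$, then $f=\tf$ on
$[0,t_1]$.
\end{lem}

\begin{proof}
By Jensen's inequality, $\|U_{f_r}\|_\infty\le Cr^{2/|\ga|-1}$ and
$\|B_{f_r}\|_\infty\le Cr^{1/|\ga|-1}$. So \eqref{fg2} and continuity at $0$
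give $\cW_2(f_0,f_s)\le Cs^{1/|\ga|}$, and the same holds for $\tf$. By
\eqref{fg}, $\cW_2^2(f_t,\tf_t)\le Cs^{2/|\ga|}(t/s)^{1/|\ga|}$. Let $s\to0$.
\end{proof}

We also need a variant of the ellipticity estimate of \cite{DV}.

\begin{lem}\label{ell}
Let $f$ be a weak solution such that $f_0$ is not carried by a plane. There are
$c_0\in(0,1]$ and $t_0>0$ such that, for $t\le t_0$, $v\in\R^3$ and $|e|=1$,
$$\int|z|^\ga(z\cdot e)^2f_t(dv_*)\ge c_0\jp v^\ga .$$
In particular, $A_{f_t}(v)\ge c_0\jp v^\ga I$.
\end{lem}

\begin{proof}
Choose a continuous $\chi:\R^3\to[0,1]$, supported in a ball $\BB(0,R)$, such
that $\chi f_0$ is not carried by a plane. The covariance matrix of $\chi f_t$
is continuous in $t$ and positive definite at $t=0$. Hence
$\int(z\cdot e)^2\chi(v_*)f_t(dv_*)\ge c$ for small $t$, uniformly in $v$ and
$e$. Moreover $|z|^\ga\ge(R+|v|)^\ga$ on the support of $\chi$. The last claim
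follows from $a(z)e\cdot e\ge|z|^\ga(z\cdot e')^2$, where $e'$ is a unit vector
orthogonal to $e$.
\end{proof}

\section{Moderately soft potentials}\label{s3}

Let $\ga\in[-2,0)$. For a weak solution $f$, write $U(s,v)=U_{f_s}(v)$, and let
$\Lambda(s,v)$ be the largest eigenvalue of $A_{f_s}(v)$. The trace of
$A_{f_s}$ is $2U$, and $\Lambda\le U$. So the diffusion acts in at least two
directions, which is enough to integrate $|z|^\ga$ when $\ga>-2$. The next
proposition makes this quantitative.

\begin{prop}\label{barrier}
Let $x\in\R^3$, $R,t>0$, $\theta\in(0,1]$, $\alpha\in(0,2]$, and let
$\kappa:[0,t]\to(0,\infty)$ be continuous. Put
$n(s,v)=\int_{0<|z|\le R}|z|^{\ga+2}f_s(dv_*)$, and assume that
\begin{equation}\label{cond}
\alpha\kappa+6n\le U,\qquad \Lambda+12n+2\theta U\le\kappa
\qquad\text{on }[0,t]\times\BB(x,R).
\end{equation}
Then for all $r>0$, with $\tau_0=r^2+\int_0^t\kappa$ and a universal constant
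$C$,
$$f_t(\BB(x,r))\le Cr^{2\alpha}e^{tR^\ga/\theta}
\Big(\tau_0^{-\alpha}\int e^{-|v-x|^2/(2\tau_0)}f_0(dv)+t\,\Xi\Big),$$
where
$\Xi=\sup\{(\kappa(s)+U(s,v))|v-x|^{-2\alpha-2}:\ s\le t,\ |v-x|>R\}$.
\end{prop}

\begin{proof}
Put $\tau(s)=r^2+\int_s^t\kappa$, $y=v-x$, $Y=|y|^2/\tau$ and $G=e^{-Y/2}$. We
use $\tau^{-\alpha}G$ as a test function. We have
$$\partial_s(\tau^{-\alpha}G)=\kappa\tau^{-\alpha-1}(\alpha-Y/2)G,\qquad
\tfrac12A_{f_s}:D^2G\le\tau^{-1}(\Lambda Y/2-U)G .$$

\step1 Consider the drift term for pairs with $|z|\le R$. Stars denote values at
$v_*$. Assume $|y|\le|y_*|$. Since $(2+Y)e^{-Y/2}$ decreases in $Y$, the mean
value theorem in the radial variable gives $|y|\,|G-G_*|\le|z|(2+Y)G$. Hence
$$|\nabla G(v)-\nabla G(v_*)|\le\tau^{-1}\big(|z|G_*+|y|\,|G-G_*|\big)
\le3|z|\tau^{-1}(1+Y)G .$$
By symmetry, these pairs contribute at most $6\tau^{-1}\int n(1+Y)G\,df_s$ to
$\iint\cL G\,df_sdf_s$.

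\step2 The pairs with $|z|>R$ contribute $\int B'\cdot\nabla G\,df_s$ to the
drift term, where $B'(v)=\int_{|z|>R}b(z)f_s(dv_*)$. By the Cauchy--Schwarz
inequality, $|B'|^2\le4UR^\ga$. Thus
$$|B'\cdot\nabla G|\le\big(\theta UY/\tau+R^\ga/\theta\big)G .$$

\step3 Setting $\Phi(s)=\tau^{-\alpha}\int G\,df_s$, we have shown that
$$\Phi'\le\frac{R^\ga}\theta\Phi+\int\tau^{-\alpha-1}G
\Big[\alpha\kappa+6n-U+\frac Y2\big(\Lambda+12n+2\theta U-\kappa\big)\Big]df_s .$$
The bracket is nonpositive on $\BB(x,R)$ by \eqref{cond}. Elsewhere it is at
most $C(\kappa+U)(1+Y)$, and $\tau^{-\alpha-1}(1+Y)G\le C|y|^{-2\alpha-2}$. So
$\Phi'\le R^\ga\Phi/\theta+C\Xi$. We conclude by Gronwall's lemma, since
$\Phi(t)\ge e^{-1/2}r^{-2\alpha}f_t(\BB(x,r))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}-(i)]
Put $\sigma=\ga+2\in(0,2)$. In Steps 1 and 2, $f$ is any weak solution with
$f_0\in\mathcal K$, and constants depend only on $\ga,\mathcal K,T$.

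\step1 Let $\psi$ be smooth, with $0\le\psi\le|v|^2$, $\psi=0$ on $\BB(0,1)$
and $\psi=|v|^2$ outside $\BB(0,2)$. For $\psi_L=L^2\psi(\cdot/L)$,
$$|\cL\psi_L|\le C|z|^\sigma\ind_{\{|v|\vee|v_*|\ge L\}}
\le CL^\ga(|v|^2+|v_*|^2).$$
Hence $\int\psi_L\,df_s\le\int\psi_L\,df_0+CL^\ga$ for $s\le T$. So all the
measures $f_s$ lie in a fixed compact subset of $\cP_2$. As the variance is
conserved, this set can be taken free of Dirac masses. On it, $U_\mu(x)$ is
positive and continuous in $(\mu,x)$. Using Markov's inequality for large
$|x|$, we get
$$c\jp x^\sigma\le U(s,x)\le C\jp x^\sigma .$$

\step2 Fix $\alpha\in(|\ga|/2,1)$, and $\theta>0$ with
$\alpha(1+17\theta)\le1-7\theta$. Let $R=\rho\jp x$ with $\rho\le1$. On
$\BB(x,R)$,
$$|U(s,v)-U(s,x)|+n(s,v)\le C(\rho^\sigma+\rho)\jp x^\sigma .$$
We fix $\rho$, independent of $x$, so that this is at most $\theta U(s,x)$.
Since $\Lambda\le U$, condition \eqref{cond} holds with
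$\kappa(s)=(1+17\theta)U(s,x)$. Outside $\BB(x,R)$ we have
$\kappa+U\le C|v-x|^2$, so $\Xi\le C$. Also $\tau_0\ge ct$ and $R^\ga\le C$.
Proposition \ref{barrier} gives
$$f_t(\BB(x,r))\le C(r^2/t)^\alpha\qquad(x\in\R^3,\ r>0,\ t\le T).$$
Since $2\alpha>|\ga|$, summing over the radii $2^{-k}\sqrt t$ yields
$J_\ga(f_t)\le Ct^{\ga/2}$.

\step3 This bound is integrable in time. So \eqref{fg} gives the stability
estimate, and uniqueness when $f_0$ is not a Dirac mass. A Dirac mass is a
stationary solution, and conservation of momentum and energy leaves no other
solution with this initial value.

For existence, approximate a non-Dirac $f_0$ in $\cP_2$ by data with finite
entropy, and take the solutions of \cite{V98}. By the stability estimate they
converge in $C([0,T],\cP_2)$. The limit satisfies \eqref{weak}, because
$\cL\varphi$ is continuous with subquadratic growth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}-(ii)]
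Let $f$ be a weak solution such that $f_0$ has no atom and is not carried by a
plane. Here $U(s,v)=1-f_s(\{v\})$, and Lemma \ref{ell} gives
$\Lambda(s,v)\le1-c_0\jp v^{-2}$ for $s\le t_0$.

\step1 Fix $\delta\in(0,c_0/320]$. There are $\rho\in(0,1/8]$ and
$t_\delta\in(0,t_0\wedge1]$ such that, with $R=\rho\jp x$,
\begin{equation}\label{small}
f_s(\BB(x,2R))\le\delta\jp x^{-2}\qquad(x\in\R^3,\ s\le t_\delta).
\end{equation}
For large $|x|$, this follows from the uniform integrability of $|v|^2$ under
the $f_s$. For bounded $x$, it follows by compactness from narrow continuity
and the absence of atoms in $f_0$.

\step2 Put $\theta=c_0\jp x^{-2}/32$. On $[0,t_\delta]\times\BB(x,R)$ we have
$\Lambda\le1-8\theta$, $n\le\theta/10$ and $1-\theta/10\le U\le1$. So
\eqref{cond} holds with $\kappa=1-4\theta$ and $\alpha=1+\theta$. Moreover
$R^{-2}/\theta=32/(c_0\rho^2)$ does not depend on $x$, and
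$\Xi\le2\rho^{-6}\jp x^{-2}$.

Let $r^2\le t$. Then $t/2\le\tau_0\le2t$, and by \eqref{small},
$$\int e^{-|v-x|^2/(2\tau_0)}f_0(dv)\le\delta\jp x^{-2}+e^{-R^2/t}
\le(\delta+t\rho^{-2})\jp x^{-2}.$$
After decreasing $t_\delta$, Proposition \ref{barrier} gives, with $C$
universal,
$$f_t(\BB(x,r))\le C\delta\jp x^{-2}(r^2/t)^{1+\theta}
\qquad(r^2\le t\le t_\delta).$$
A dyadic sum then shows that
$$\int_{|v-x|\le\sqrt t}|v-x|^{-2}f_t(dv)
\le\frac{C\delta\jp x^{-2}}{\theta t}\le\frac{C\delta}{c_0t}.$$
By \eqref{small}, the rest of $J_{-2}(f_t,x)$ is at most $\delta/t+\rho^{-2}$.
As $\delta$ is arbitrary, $tJ_{-2}(f_t)\to0$ when $t\to0$. Lemma \ref{nagumo}
gives uniqueness near $t=0$.

\step3 If $H(f_0)<\infty$, let $f$ be an H-solution and $\tf$ any weak solution
starting from $f_0$. The set of times at which they agree is closed. Each $f_t$
has a density, so Step 2 can be restarted from any such time. Hence $\tf=f$.
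\end{proof}

\section{A comparison principle}\label{s4}

From now on $\ga\in[-3,-2)$. In this section, $f$ is a weak solution on $[0,T]$
such that $f_0$ has a density and $A_{f_t}\ge c_0\jp v^\ga I$ on $[0,T]$. We do
not assume that $f_t$ has a density for $t>0$.

Let $\varrho(y)=c\jp y^{-12}$ have integral one, and let
$\varrho_\eps=\eps^{-3}\varrho(\cdot/\eps)$ for $\eps\in(0,1]$. Put
$$f^\eps=\varrho_\eps*f,\qquad A^\eps=A_{f^\eps}+\eps^2I,\qquad
B^\eps=\dv A^\eps=B_{f^\eps}.$$
The matrix $A^\eps$ is uniformly elliptic. It is bounded and uniformly
continuous in $t$, together with all its derivatives in $v$. So the equation
$\partial_tu=\frac12A^\eps:D^2u$ has a positive evolution family $P_{s,t}$ with
Gaussian bounds \cite[Chapter 9]{Fr}.

Given $r_0\in(0,1]$, let $\Gamma_0$ be the operator $\Gamma$ with its kernel
restricted to $|z|\le r_0$. For $\ga=-3$ this means $\Gamma_0=\Gamma$. With
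$C_0=r_0^\ga$, we have $\Gamma\le\Gamma_0+C_0$ on probability densities. We
compare $f^\eps$ with solutions, in the sense of Duhamel's formula, of
\begin{equation}\label{semi}
\partial_tu=\tfrac12A^\eps:D^2u+(\Gamma_0[u]+C_0)u .
\end{equation}

\begin{prop}\label{comp}
For small $\eps$, let $u^\eps\ge0$ solve \eqref{semi} on $[0,T]$, with an
initial value $u_0$ independent of $\eps$. Assume that the $u^\eps$ are
uniformly bounded, and that $\|\Gamma_0[u^\eps_t]\|_\infty\le\omega(t)$ for a
bounded function $\omega$. Then for $t\le T$,
$$\limsup_{\eps\to0}\int(f^\eps_t-u^\eps_t)_+
\le\exp\Big(\int_0^t\omega\Big)\int(f_0-u_0)_+ .$$
\end{prop}

The proof rests on the following commutator estimate. The error is shown to be
small only where $f^\eps$ is bounded, and this is all we need.

\begin{lem}\label{commut}
We have
$\partial_tf^\eps=\frac12\dv(A^\eps\nabla f^\eps-B^\eps f^\eps)+\dv R_\eps$,
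where for all $K,L\ge1$,
\begin{gather}
\lim_{\eps\to0}\int_0^T\!\!\int_{\BB(0,L)}|R_\eps|^2\ind_{\{f^\eps\le K\}}=0,
\qquad \int_{\BB(0,L)}|B^\eps_t|^2\le C_Lj(t),\label{c1}\\
\limsup_{\eps\to0}\int_0^T\!\!\int_{L\le|v|\le2L}
\big(|R_\eps|+(|A^\eps|+|B^\eps|)f^\eps\big)
\le CL^3\!\int_0^T\! j(t)f_t(\{|v|\ge L/2\})\,dt.\label{c2}
\end{gather}
\end{lem}

\begin{proof}
Fix $t$ with $j(t)<\infty$ and omit it from the notation. Write $A=A_f$,
$B=B_f$, $\cB=J_{\ga+1}(f,\cdot)$ and $d=\eps+|v-w|$. We have
$\cB\le j\jp v^3$ and $\int_{\BB(0,L)}\cB\le C_L$, so that
\begin{equation}\label{B2}
\int_{\BB(0,L)}\cB^2\le C_Lj .
\end{equation}
Using $\varrho_\eps(v-\cdot)$ as a test function gives the stated equation, with
$$R_\eps(v)=\frac12\int\big(A(w)-A^\eps(v)\big)\nabla\varrho_\eps(v-w)f(dw)
-\varrho_\eps*(Bf)(v)+\frac12B^\eps(v)f^\eps(v).$$

\step1 We use the elementary bounds
\begin{gather*}
|\nabla\varrho_\eps(v-w)|\le C\varrho_\eps(v-w)/d,\qquad
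\int d\,\varrho_\eps(v-w)|w|^{\ga+1}dw\le C\eps|v|^{\ga+1},\\
|a(z)-a(z')|\le C|z-z'|\big(|z|^{\ga+1}+|z'|^{\ga+1}\big).
\end{gather*}
They imply $|B^\eps|\le C\cB$, $|A^\eps-A|\le C\eps(1+\cB)$ and
$|A(w)-A(v)|\le C|v-w|(\cB(v)+\cB(w))$. With \eqref{B2}, this gives the second
part of \eqref{c1}. We claim that
\begin{equation}\label{Rb}
|R_\eps|\le C(1+\cB)f^\eps+CN_\eps,
\end{equation}
where
$$N_\eps(v)=\frac1\eps\iint_{|w-w_*|\le2d}|w-w_*|^{\ga+2}
\varrho_\eps(v-w)f(dw_*)f(dw).$$
It remains to bound the integrals against $f(dw)f(dw_*)$ of
$$\big(a(w-w_*)-a(v-w_*)\big)\nabla\varrho_\eps(v-w)\quad\text{and}\quad
b(w-w_*)\varrho_\eps(v-w).$$

If $|w-w_*|>2d$, then $|v-w_*|\le\frac32|w-w_*|$. So both integrands are at
most $C|v-w_*|^{\ga+1}\varrho_\eps(v-w)$, which contributes $C\cB f^\eps$.

If $|w-w_*|\le2d$, then $|a(v-w_*)|\le Cd|v-w_*|^{\ga+1}$, which again
contributes $C\cB f^\eps$. The term $a(w-w_*)$ contributes $CN_\eps$, and so
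does $b(w-w_*)$ when $|w-w_*|>\eps$. On the symmetric set $|w-w_*|\le\eps$, we
use that $b$ is odd to replace $\varrho_\eps(v-w)$ by
$\frac12(\varrho_\eps(v-w)-\varrho_\eps(v-w_*))$. This is at most
$C|w-w_*|\varrho_\eps(v-w)/\eps$, so the contribution is $CN_\eps$. This proves
\eqref{Rb}.

We also have $N_\eps(v)\le Cj\int(d/\eps)\varrho_\eps(v-w)\jp w^3f(dw)$ and
$|A^\eps|+|B^\eps|\le Cj\jp v^3$. Together with \eqref{Rb}, these bounds give
\eqref{c2}.

\step2 Since $|z|^{2\ga+4}\le1+|z|^{\ga+1}$, two applications of the
Cauchy--Schwarz inequality give
$$N_\eps(v)^2\le Cj\eps^{-2}f^\eps(v)
\int\varrho_\eps(v-w)f(\BB(w,2d))\jp w^3f(dw).$$
For $w'\in\BB(w,2d)$ we have $\varrho_\eps(v-w)\le C\varrho_\eps(v-w')$. So if
$f^\eps(v)\le K$,
$$\varrho_\eps(v-w)f(\BB(w,2d))\le\min\big(CK,\varrho_\eps(v-w)\big).$$
As $\varrho_\eps(y)\le C\eps^9|y|^{-12}$, the integral of the right side over
$v\in\BB(0,L)$ is at most $C_{K,L}\eps^{9/4}\jp w^{-3}$. Therefore
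\begin{equation}\label{Nb}
\int_{\BB(0,L)}N_\eps^2\ind_{\{f^\eps\le K\}}\le C_{K,L}\,\eps^{1/4}j .
\end{equation}

\step3 We show that $R_\eps\to0$ almost everywhere. Let $f^{ac}$ be the density
of the absolutely continuous part of $f$. By Step 1, $A$ is locally Lipschitz.
So at almost every $v$, it is differentiable and $\dv A(v)=B(v)$. By the
differentiation theorem for measures, we also have, for almost every $v$,
\begin{gather*}
f^\eps(v)\to f^{ac}(v),\qquad B^\eps(v)\to B(v),\qquad
\varrho_\eps*(Bf)(v)\to B(v)f^{ac}(v),\\
\int(w-v)_k\,\partial_l\varrho_\eps(v-w)f(dw)\to\delta_{kl}f^{ac}(v).
\end{gather*}
At such a point, $A^\eps(v)=A(v)+o(\eps)$ because $\varrho$ is even. Expand
$A(w)$ to first order at $v$. The remainder is $o(|w-v|)$ near $v$ and grows
polynomially at infinity, with degree at most four, so its contribution tends
to $0$. Hence $R_\eps(v)\to(\frac12-1+\frac12)B(v)f^{ac}(v)=0$.

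Finally, on $\{f^\eps\le K\}$, \eqref{Rb} gives
$|R_\eps|\le\min(|R_\eps|,CK(1+\cB))+CN_\eps$. The first part of \eqref{c1}
follows from \eqref{B2}, dominated convergence and \eqref{Nb}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{comp}]
Let $K$ be such that $u^\eps\le K-1$, and put $h=f^\eps-u^\eps$. Since
$\frac12A^\eps:D^2u=\frac12\dv(A^\eps\nabla u-B^\eps u)-\Gamma[f^\eps]u$, we have
$$\partial_th=\tfrac12\dv(A^\eps\nabla h-B^\eps h)+\dv R_\eps+S,$$
where
$S=(\Gamma[f^\eps]-\Gamma_0[u^\eps]-C_0)u^\eps\le\Gamma_0[h_+]u^\eps$. As
$\Gamma_0$ is symmetric, $\int S_+\le\omega\int h_+$.

For $\eta\in(0,1)$, let $\beta$ be the $C^1$ function vanishing on
$(-\infty,0]$ with $\beta''=\eta^{-1}\ind_{(0,\eta)}$. Then $0\le\beta'\le1$,
$0\le\beta(h)\le h\beta'(h)\le f^\eps$ and $h_+\le\beta(h)+\eta$. Let
$\chi=\chi_1(\cdot/L)$, where $\chi_1$ is a smooth cutoff equal to $1$ on
$\BB(0,1)$ and supported in $\BB(0,2)$. Multiplying by $\beta'(h)\chi$ gives
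\begin{align*}
\frac d{dt}\int\beta(h)\chi\le{}&
\int\chi\beta''(h)\nabla h\cdot
\Big(-\frac12A^\eps\nabla h+\frac12B^\eps h-R_\eps\Big)
+\omega\int h_++E,\\
E={}&\frac12\int\beta(h)\big(A^\eps:D^2\chi+B^\eps\cdot\nabla\chi\big)
+\int\beta'(h)\Big(\frac12B^\eps h-R_\eps\Big)\cdot\nabla\chi .
\end{align*}

On $\BB(0,2L)$, $A^\eps$ is bounded below uniformly in $\eps$. Where
$\beta''(h)\ne0$, we have $0<h<\eta$ and $f^\eps\le K$. By Young's inequality,
the first integral on the right is therefore at most
$$C_L\,\eta\,j+C_L\,\eta^{-1}\int_{\BB(0,2L)}|R_\eps|^2\ind_{\{f^\eps\le K\}} .$$
By \eqref{c2},
$$\limsup_{\eps\to0}\int_0^T|E|\,dt
\le C\int_0^Tj(t)L^2f_t(\{|v|\ge L/2\})\,dt .$$
This tends to $0$ as $L\to\infty$, by dominated convergence and the bound on
the energy. Finally, $\int h_+\le\int\beta(h)\chi+C_L\eta+CL^{-2}$, and
$f^\eps_0\to f_0$ in $L^1$. We apply Gronwall's lemma, and let $\eps\to0$, then
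$\eta\to0$, then $L\to\infty$.
\end{proof}

\section{Very soft potentials}\label{s5}

\subsection{Weights}

A smooth function $\la>0$ is called \emph{admissible} for a weak solution $f$
if it equals a multiple of $\jp v^\ga$ outside a ball, and if
$A_{f_t}\ge2\la I$ for all small $t$. Then $A^\eps\ge\la I$ for small $t$ and
$\eps$. We put
$$\nu(dv)=\la^{-3/2}dv,\qquad
\|u\|_{(p)}=\|\la^{(3+\ga)/2}u\|_{L^p(\nu)},$$
and we denote by $\|u\|_{(p,\infty)}$ the corresponding weak quasi-norm. Note
that $\|u\|_{(p_c)}=\|u/\la\|_{L^{p_c}}$. Under (H1), the data are small in the
critical norm for a suitable weight.

\begin{lem}\label{data}
Assume {\rm(H1)}. Let $f,\tf$ be weak solutions starting from $f_0$, and let
$\delta>0$. There are a weight $\la$, admissible for both, and a decomposition
$f_0=f'+f''$ into nonnegative functions, such that
$\|f'\|_{(p_c,\infty)}\le\delta$ and $f''$ is bounded with compact support.
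\end{lem}

\begin{proof}
We may assume that the $x_i$ are distinct. Write $f_0=g_0+\sum_is_i$, with
$0\le g_0\le g$ and $0\le s_i\le K|v-x_i|^{-5-\ga}\ind_{\BB(x_i,1)}$. It
suffices to make each term arbitrarily small by removing a bounded, compactly
supported part. For $g_0$ this is possible with any admissible weight, since
$\|g_0\|_{(p_c)}<\infty$. For $s_i$ there are two cases.

\smallskip\noindent{\it Case 1: $\int a(x_i-v)e\cdot e\,f_0(v)dv=\infty$ for
every unit vector $e$.} The map $(t,v,e)\mapsto\int a(z)e\cdot e\,f_t(dv_*)$ is
lower semicontinuous, and the unit sphere is compact. So for any $M$, we have
$A_{f_t}(v)\ge2MI$ for $(t,v)$ near $(0,x_i)$, and likewise for $\tf$. By Lemma
\ref{ell} and a partition of unity, there is an admissible weight equal to $M$
on a small ball $\BB_i$ centered at each such $x_i$. Then
$\|s_i\ind_{\BB_i}\|_{(p_c,\infty)}\le CK/M$, and $s_i$ is bounded outside
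$\BB_i$. We fix $M$ large, and this fixes $\la$.

\smallskip\noindent{\it Case 2: the integral is finite for some $e$.} Put
$\phi(y)=|y|^{5+\ga}s_i(x_i+y)\le K$. Then
$$\int\phi(y)\frac{|y\times e|^2}{|y|^2}\frac{dy}{|y|^3}<\infty .$$
The measure $dy/|y|^3$ is scale invariant, so $\phi(r\,\cdot)\to0$ locally in
measure as $r\to0$. With $k=r^{-5-\ga}$, we obtain
$$k^{p_c}|\{s_i>k\}|=\big|\{y:\ \phi(ry)>|y|^{5+\ga}\}\big|\longrightarrow0,$$
because the last set lies in a fixed ball. Hence
$\|s_i\ind_{\{s_i>k\}}\|_{(p_c,\infty)}\to0$ as $k\to\infty$.
\end{proof}

\subsection{Linear estimates}

In the next lemma, the time $t_1$ depends on the weight, but the constant $C_p$
does not.

\begin{lem}\label{lin}
The operators $P_{s,t}$ contract $L^p(dv)$ for $1<p\le\infty$. Let $\la$ be
admissible, and let $1<p<\infty$. There is $t_1>0$ such that, for small $\eps$,
$0\le s<t\le t_1$ and $p\le q\le\infty$,
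$$\|P_{s,t}u\|_{(q)}\le C_p(t-s)^{-\frac32(\frac1p-\frac1q)}\|u\|_{(p)},
\qquad\|P_{s,t}u\|_{(\infty)}\le2\|u\|_{(\infty)},$$
where $C_p$ depends only on $p$.
\end{lem}

\begin{proof}
We drop the superscript $\eps$ on $A$ and $B$. It suffices to consider
nonnegative data in $C_c^\infty$. In this proof, $C$ may depend on $\la$ and on
the exponents. The equation and its adjoint, the latter in reversed time, read
$$\partial_tu=\tfrac12\dv(A\nabla u)-\tfrac12B\cdot\nabla u,\qquad
\partial_t\phi=\tfrac12\dv(A\nabla\phi)+\tfrac12\dv(B\phi)
=\tfrac12\partial_{kl}(A_{kl}\phi).$$

\step1 Let $W$ be a power of $\la$. By \eqref{Uj},
$|A|(|D^2W|+|\nabla W|^2/W)\le CjW$. Let $1<k<\infty$, and let $\xi$ be $u$ or
$\phi$. Multiply the equation by $k\xi^{k-1}W$. In both cases, the term
containing $\dv B\le0$ has a favorable sign, and we get
$$\frac d{dt}\int\xi^kW+\frac{2(k-1)}k\int WA\nabla\xi^{k/2}\cdot\nabla\xi^{k/2}
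\le\frac12\Big|\int A\nabla\xi^k\cdot\nabla W\Big|
+\frac12\Big|\int\xi^kB\cdot\nabla W\Big| .$$
For $W=1$ this gives the contraction property, the case $p=\infty$ being the
maximum principle. In general, $B=\dv A$ gives
$\int\xi^kB\cdot\nabla W=-\int A\nabla\xi^k\cdot\nabla W-\int\xi^kA:D^2W$. By
Young's inequality and $A\ge\la I$,
\begin{equation}\label{en}
\frac d{dt}\int\xi^kW+\frac{k-1}k\int\la W|\nabla\xi^{k/2}|^2\le Cj\int\xi^kW .
\end{equation}
Also, $\frac d{dt}\int\phi W=\frac12\int\phi A:D^2W\le Cj\int\phi W$. We choose
$t_1$ so that $C\int_0^{t_1}j\le\log2$ for the finitely many constants $C$ that
occur in the proof. Then \eqref{en} gives $\|P_{s,t}u\|_{(p)}\le2\|u\|_{(p)}$.

\step2 Put $\bar\phi=\la^{-\ga/2}\phi$, so that
$\int\phi u\,dv=\int\bar\phi\,\la^{(3+\ga)/2}u\,d\nu$. By Step 1,
$\|\bar\phi\|_{L^1(\nu)}$ at most doubles. By duality, this is the bound in
$\|\cdot\|_{(\infty)}$.

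Now take $k=p/(p-1)$ and $W=\la^{-(k\ga+3)/2}$, and put
$X=\int\phi^kW=\|\bar\phi\|^k_{L^k(\nu)}$. Sobolev's inequality for
$\phi^{k/2}(\la W)^{1/2}$ gives
$$\|\bar\phi\|^k_{L^{3k}(\nu)}\le C_S\int\la W|\nabla\phi^{k/2}|^2+CX,$$
with $C_S$ universal. Assume that $\|\bar\phi\|_{L^1(\nu)}=1$ initially. By
\eqref{en} and H\"older's inequality,
$$X'+c_pX^{1+\frac2{3(k-1)}}\le CjX,$$
where $c_p>0$ depends only on $p$. So after a time $t-s$, we have
$\|\bar\phi\|_{L^k(\nu)}\le C_p(t-s)^{-3/(2p)}$. By duality, this is the case
$q=\infty$. The other values of $q$ follow from H\"older's inequality.
\end{proof}

\subsection{Regularity of all weak solutions}

Put $\alpha_p=\frac32(\frac1{p_c}-\frac1p)$. We fix an exponent $q$ with
$$\frac{4+\ga}3<\frac1q<\frac{6+\ga}6,\qquad
\text{taking } q=\frac{13}6\text{ if }\ga=-3 .$$
Define $q_1$ and $p_1$ by $\frac1{q_1}=\frac1q-\frac{3+\ga}3$ and
$\frac1{p_1}=\frac1q+\frac1{q_1}$. Then
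$$1<p_1<p_c<q\le q_1<\infty,\qquad 0<\alpha_q<\tfrac12,\qquad
\tfrac3{2q_1}=1-\alpha_q .$$

Given $\la$, we choose $r_0$ so that $\la(v)\le2\la(v')$ whenever
$|v-v'|\le r_0$. Note that $\|u\|_{(q)}=\|\la^{-3/(2q_1)}u\|_{L^q}$. The
Hardy--Littlewood--Sobolev inequality thus gives
$\|\Gamma_0[u]\|_{L^{q_1}(\nu)}\le C\|u\|_{(q)}$. Splitting the kernel at an
optimal radius gives a bound on $\|\Gamma_0[u]\|_\infty$. With
$\vartheta=q(3+\ga)/3\in[0,1)$, we obtain
\begin{equation}\label{nl}
\|\Gamma_0[u]u\|_{(p_1)}\le C\|u\|_{(q)}^2,\qquad
\|\Gamma_0[u]\|_\infty\le C\|u\|_{(q)}^\vartheta\|u\|_{(\infty)}^{1-\vartheta},
\end{equation}
where $C$ depends only on $\ga$. Both bounds are trivial if $\ga=-3$. Observe
that $\vartheta\alpha_q+(1-\vartheta)\alpha_\infty=1$.

\begin{prop}\label{reg}
Let $f$ be a weak solution.

(i) There are $\delta_*,C_*>0$, depending only on $\ga$, with the following
property. Assume {\rm(H1)}, let $\delta\le\delta_*$, and let $\la$ be given by
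Lemma \ref{data}. Then for some $t_1>0$,
$$\|f_t\|_{(p)}\le C_*\delta\,t^{-\alpha_p}
\qquad(0<t\le t_1,\ p\in\{q,\infty\}).$$

(ii) Under {\rm(H2)}, $f\in L^\infty([0,t_1],L^p)$ for some $t_1>0$.
\end{prop}

\begin{proof}
For $N\ge1$, let $u_0=f_0\wedge N$. Starting from $u^0=0$, define
$$u^{m+1}_t=e^{C_0t}P_{0,t}u_0
+\int_0^te^{C_0(t-s)}P_{s,t}\big(\Gamma_0[u^m_s]u^m_s\big)ds .$$
This sequence is nondecreasing. We take $t_1\le1$ so small that
$e^{C_0t_1}\le2$ and Lemma \ref{ell} applies. It will be decreased further, but
never in a way that depends on $N$ or $\eps$. In Steps 1 to 3 we prove (i), and
$C,c$ depend only on $\ga$.

\step1 Split $f'$ according to whether $\la^{(3+\ga)/2}f'$ exceeds
$\delta t^{-\alpha_\infty}$. The upper part has $\|\cdot\|_{(p_1)}$ norm at
most $C\delta t^{-\alpha_{p_1}}$. The lower part has $\|\cdot\|_{(p)}$ norm at
most $C\delta t^{-\alpha_p}$, for $p\in\{q,\infty\}$. So does $f''$, if $t_1$
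is small. By Lemma \ref{lin},
$$\|P_{0,t}u_0\|_{(p)}\le\|P_{0,t}f_0\|_{(p)}\le C\delta t^{-\alpha_p}.$$

\step2 Let
$X_m=\max_{p\in\{q,\infty\}}\sup_{t\le t_1}t^{\alpha_p}\|u^m_t\|_{(p)}$. By
\eqref{nl},
$$\|\Gamma_0[u^m_s]u^m_s\|_{(p_1)}\le CX_m^2s^{-2\alpha_q},\qquad
\|\Gamma_0[u_s^m]\|_\infty\le CX_m/s .$$
By Lemma \ref{lin}, the $\|\cdot\|_{(q)}$ norm of the Duhamel integral is at
most
$$CX_m^2\int_0^t(t-s)^{\alpha_q-1}s^{-2\alpha_q}ds\le CX_m^2t^{-\alpha_q}.$$
Its $\|\cdot\|_{(\infty)}$ norm is at most
$$CX_m^2\Big(\int_0^{t/2}(t-s)^{-\frac3{2p_1}}s^{-2\alpha_q}ds
+\int_{t/2}^ts^{-1-\alpha_\infty}ds\Big)\le CX_m^2t^{-\alpha_\infty}.$$
Thus $X_{m+1}\le C\delta+CX_m^2$. If $\delta_*$ is small, $X_m\le C_*\delta$
for all $m$.

Since $\|\Gamma_0[u]\|_\infty\le C\|u\|_\infty$, induction also gives
$\|u^m_t\|_\infty\le4N$ for $t\le c/N$. So
$\|\Gamma_0[u^m_t]\|_\infty\le\omega(t)$, where $\omega(t)=CN$ for $t\le c/N$
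and $\omega(t)=C\delta/t$ afterwards. By Gronwall's lemma, the $u^m$ are
bounded uniformly in $m$ and $\eps$. Their limit $u^{\eps,N}$ solves
\eqref{semi} and satisfies the same bounds.

\step3 We have $\int_0^{t_1}\omega\le C+C\delta\log N$. Under (H1),
$f_0\in L^{p_c,\infty}(dv)$, so $\int(f_0-N)_+=O(N^{1-p_c})$. Proposition
\ref{comp} gives
$$\limsup_{\eps\to0}\int(f^\eps_t-u^{\eps,N}_t)_+=O(N^{C\delta+1-p_c}).$$
We choose $\delta_*$ so that $C\delta_*<p_c-1$. Then, along a suitable sequence
with $N\to\infty$ and $\eps\to0$, the functions $f^\eps_t\wedge u^{\eps,N}_t$
converge narrowly to $f_t$. Point (i) follows by lower semicontinuity of the
norms.

\step4 Under (H2), take $r_0=1$, so that
$\|\Gamma_0[u]\|_\infty\le C\|u\|_{L^p}$. As $P_{s,t}$ contracts $L^p$,
induction gives $\|u^m_t\|_{L^p}\le4\|f_0\|_{L^p}$ for $t\le t_1$, if $t_1$ is
small. So $\omega$ can be taken constant and independent of $N$. Since
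$\int(f_0-N)_+\to0$, we conclude as in Step 3.
\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $f,\tf$ be weak solutions starting from $f_0$.

\step1 Under (H2), both lie in $L^\infty([0,t_1],L^p)$ by Proposition
\ref{reg}-(ii). If $\ga>-3$, we have $J_\ga(f_t)\le1+C\|f_t\|_{L^p}$. So
$f=\tf$ on $[0,t_1]$, by Proposition \ref{known}, for every $\ga\in[-3,-2)$.

\step2 Assume (H1) and $\ga>-3$. Proposition \ref{reg}-(i) and \eqref{nl} give
$J_\ga(f_t)\le C\delta/t+C_0$ for small $t$, where $C$ depends only on $\ga$.
The same holds for $\tf$. For $\delta$ small, Lemma \ref{nagumo} applies.

\step3 Assume (H1) and $\ga=-3$. Now $\|u\|_{(p)}=\|u\|_{L^p(\nu)}$ and
$q=13/6$. On $(0,t_1]$, both solutions satisfy
\begin{equation}\label{cb}
\|f_t\|_{(q)}\le C_*\delta t^{-4/13},\qquad\|f_t\|_\infty\le C_*\delta t^{-1}.
\end{equation}
Below, $C$ is universal, $C'$ may depend on $\la$ and $f_0$, and $\delta\le1$.
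We have $\int_{|z|>r_0}|z|^{-2}f_t(dv_*)\le C'\jp v^{-2}$. Treating
$|z|\le r_0$ as in \eqref{nl}, we get
\begin{equation}\label{cb2}
\begin{aligned}
\|\la^{-1/2}J_{-2}(f_t,\cdot)\|_\infty+\|\la^{-1/2}f_t\|_{L^3}
&\le C\|f_t\|_{(q)}^{q/3}\|f_t\|_\infty^{1-q/3}+C'\\
&\le C\delta t^{-1/2}+C'.
\end{aligned}
\end{equation}

Put $h=f-\tf$, $\psi=(-\Delta)^{-1}h$ and $E(t)=\|\nabla\psi_t\|_{L^2}^2$.
Since $|\hat h(\xi)|\le C'|\xi|$, the function $\psi$ is bounded in $H^2$,
locally in $t\in(0,t_1]$. On the same time intervals, $\partial_th$ is bounded
in $H^{-2}$. We may therefore use $\psi$ as a test function:
$$\frac12E'=\frac12\int(A_fh+A_h\tf):D^2\psi+\int(B_fh+B_h\tf)\cdot\nabla\psi .$$
We have $|\nabla A_f|+|B_f|\le CJ_{-2}(f,\cdot)$. Writing $h=-\Delta\psi$,
integrating by parts twice and using $A_f\ge\la I$, we find
$$\int hA_f:D^2\psi\le-\int\la|D^2\psi|^2
+C\int J_{-2}(f,\cdot)|\nabla\psi||D^2\psi| .$$
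The last integral also controls $\int hB_f\cdot\nabla\psi$. Next,
$B_h=8\pi\nabla\psi$. Since $|\hat a(\xi)|\le C|\xi|^{-2}$, we also have
$\|A_h\|_{L^6}\le C\|\nabla A_h\|_{L^2}\le CE^{1/2}$. By the inequalities of
H\"older and Young, and by \eqref{cb} and \eqref{cb2},
\begin{equation}\label{E1}
E'\le C\Big(\|\la^{-1/2}J_{-2}(f,\cdot)\|_\infty^2+\|\la^{-1/2}\tf\|_{L^3}^2
+\|\tf\|_\infty\Big)E\le\Big(\frac{C\delta}t+C'\Big)E .
\end{equation}

\step4 We show that $E$ vanishes at $t=0$ at a polynomial rate. Interpolating
\eqref{cb} with the mass gives $\|f_t\|_{L^2}\le C't^{-2/7}$. Hence
$$\iint|z|^{-1}f_t(dv)f_t(dv_*)\le C\|f_t\|_{L^{6/5}}^2
\le C\|f_t\|_{L^2}^{2/3}\le C't^{-4/21},$$
and the same holds for $\tf$. Taking $\varphi(v)=e^{-i\xi\cdot v}$ in
\eqref{weak}, we get $|\hat h_t(\xi)|\le C'|\xi|^2t^{17/21}$. We split
$E=c\int|\hat h|^2|\xi|^{-2}d\xi$ at $|\xi|=M$, with $M=t^{-3/10}$:
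$$E(t)\le C'\big(M^5t^{34/21}+M^{-2}t^{-4/7}\big)\le C't^{1/35}.$$
Choose $\delta$ so that $C\delta<1/35$ in \eqref{E1}. Then
$E(t)\le C's^{1/35}(t/s)^{C\delta}$ for $0<s<t\le t_1$. Letting $s\to0$ gives
$f=\tf$ on $[0,t_1]$.

\step5 Assume finally that $f\in L^\infty_{loc}((0,T],L^\infty)$. Let $[0,T^*]$
be the largest initial interval on which $f=\tf$. We have shown that $T^*>0$.
So $f_{T^*}$ is bounded and satisfies (H2). If $T^*<T$, Step 1 extends the
equality beyond $T^*$, a contradiction.
\end{proof}

\section{Applications}\label{s6}

We use the following known facts, for $\ga\in[-3,-2)$. Smooth data with a
Gaussian upper bound and finite Fisher information generate global smooth
solutions, which decay rapidly in $v$ \cite{GS}. For these solutions and
$0<\tau<T$, the quantity $\sup_{[\tau,T]}\|f_t\|_\infty$ is bounded in terms of
$\tau$, $T$, the energy, the entropy and $m_{2-\ga}(f_0)$. This is the Fisher
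information estimate of Ji \cite{Ji}, combined with the conditional $L^\infty$
bound stated there. For $\ga=-3$, Xu \cite[Theorem 1.1]{Xu} gives such a bound
without $m_{2-\ga}(f_0)$.

Let $f_0\in\cP_2$ have finite entropy and, if $\ga>-3$, a finite moment of order
$2-\ga$. Approximating $f_0$ and passing to the limit as in \cite{V98}, we
obtain an H-solution in $L^\infty_{loc}((0,\infty),L^\infty)$. When
$m_{2-\ga}(f_0)<\infty$, it is smooth for $t>0$ by \cite{Ji}.

\begin{proof}[Proof of Corollary \ref{cor}]
Under (H1) or (H2), $f_0$ lies in $L^p$ for some $p>1$, so its entropy is
finite. Point (i) follows from the facts above and Theorem \ref{thmB}.

For (ii), let $f$ be an H-solution. We first check that $m_9(f_s)$ remains
finite. For $\eta>0$, let $\varphi=\jp v^9/(1+\eta\jp v^9)$. Uniformly in
$\eta$, we have
$$|\cL\varphi|\le C|z|^{\ga+2}\varphi(v)\jp v^{-2}\ \text{ if }|z|\le1,\qquad
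|\cL\varphi|\le C(\varphi(v)+\varphi(v_*))\ \text{ otherwise}.$$
By \eqref{Uj}, $\frac d{ds}\int\varphi\,df_s\le Cj(s)\int\varphi\,df_s$. We
apply Gronwall's lemma and let $\eta\to0$.

By \eqref{desv} and Sobolev's inequality, $\jp v^\ga f_s\in L^3$ for almost
every $s$. Put $\vartheta=(p_c-1)/2\le1/4$ and
$k=|\ga|(p_c+3\vartheta)/(1-\vartheta)\le9$. H\"older's inequality gives
$$\int\big(\jp v^{|\ga|}f_s\big)^{p_c}
\le\Big(\int\jp v^{3\ga}f_s^3\Big)^\vartheta
\Big(\int\jp v^kf_s\Big)^{1-\vartheta}<\infty .$$
So for almost every $s>0$, $f_s$ satisfies (H1) with $K=0$. By (i), the family
$(f_{s+t})_{t\ge0}$ is the solution described at the beginning of this section,
with initial value $f_s$. Since $s$ can be taken arbitrarily small, $f$ is
smooth for $t>0$ and lies in $L^\infty_{loc}((0,\infty),L^\infty)$. The last
assertion follows from Theorem \ref{thmB} under (H2).
\end{proof}

\end{document}
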